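\documentclass[reqno,11pt]{amsart}
\usepackage[a4paper,centering]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\DeclareMathOperator{\Comm}{Comm}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\Int}{\mathcal{O}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}

\title{Hyperbolic manifolds without hidden symmetries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In each dimension $n\geq 3$ we construct compact orientable hyperbolic manifolds whose fundamental group is its own commensurator in the full isometry group of hyperbolic space. No finite cover of such a manifold has an orientation-reversing isometry, so chiral commensurability classes exist in all these dimensions. The systole can be taken arbitrarily large, and for $n\geq 4$ the number of examples of volume at most $v$ lies between $v^{av}$ and $v^{bv}$.
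\end{abstract}

\maketitle

\section{Introduction}

Let $M=\Gamma\backslash\Hyp^n$ be a compact hyperbolic manifold. The \emph{commensurator} $\Comm(\Gamma)$ consists of the isometries $g$ of $\Hyp^n$, orientation-preserving or not, for which $\Gamma\cap g\Gamma g^{-1}$ has finite index in $\Gamma$ and in $g\Gamma g^{-1}$. Its elements induce the isometries between finite covers of $M$. Those which normalise $\Gamma$ give the symmetries of $M$, and the others are called \emph{hidden symmetries} \cite{NR}. The commensurability class of $M$ is \emph{chiral} if every manifold in it is orientable and has no orientation-reversing homeomorphism (cf.~\cite{TWW}).

The symmetries of a single manifold can be prescribed. Long and Reid \cite{LR} constructed hyperbolic $n$-manifolds with no non-trivial orientation-preserving isometry, and Belolipetsky and Lubotzky \cite{BL} realised every finite group as a full isometry group in every dimension. Belolipetsky and Cheetham-West \cite{BC} have recently done this with arithmetic manifolds. These theorems select a subgroup of finite index in a given lattice. This leaves the commensurator unchanged, so the symmetries are only hidden. Can they be removed altogether, and, in particular, is there a chiral commensurability class in every dimension?

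For $n=2$ a generic surface group of genus at least $3$ is its own commensurator, by work of Greenberg \cite{Gr}. For $n=3$ a class is chiral whenever its invariant trace field is not stable under complex conjugation (see \cite{MR} for this invariant). In higher dimensions there are no deformations to exploit, and the familiar examples are not chiral: reflection groups, doubles, and arithmetic lattices defined by quadratic forms all have reflections in their commensurators. When $n$ is even the last family contains every arithmetic lattice. As far as we know, no torsion-free lattice equal to its commensurator has been exhibited in arbitrary dimension, and no chiral class in arbitrary even dimension.

We answer both questions.

\begin{theorem}\label{thm:main}
For every $n\geq 3$ and $R>0$ there is a compact orientable hyperbolic $n$-manifold $M=\Lambda\backslash\Hyp^n$, with systole greater than $R$, such that
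\[ \Comm(\Lambda)=\Lambda. \]
Every hyperbolic orbifold commensurable with $M$ is a finite cover of $M$, and the commensurability class of $M$ is chiral.
\end{theorem}

We assemble $M$ from pieces of incommensurable arithmetic manifolds, following Gromov and Piatetski-Shapiro \cite{GPS}. The pieces are arranged along a graph, as in the work of Raimbault \cite{Ra} and of Gelander and Levit \cite{GL}. By their arguments a commensuration must respect the pieces. What remains is to control the hidden symmetries of the pieces themselves. For this we cut a principal congruence manifold along $n+1$ disjoint hypersurfaces whose normal vectors form a basis modulo the level. An isometry which respects the boundary components is then congruent to the identity. Disjointness comes from the congruence argument of Margulis and Vinberg \cite{MV}, which Belolipetsky and Thomson \cite[Lemma~3.1]{BT} extended to cocompact groups; see also \cite{BHW}.

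\medskip

Our second result shows that such manifolds are plentiful. Burger, Gelander, Lubotzky and Mozes \cite{BGLM} proved that for $n\geq 4$ and large $v$ there are at most $v^{bv}$ hyperbolic $n$-manifolds of volume at most $v$, where $b=b(n)$. Gelander and Levit \cite{GL} obtained a lower bound of the same shape for the number of commensurability classes. It is attained already by the classes of Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:count}
Fix $n\geq 4$ and $R>0$, and let $\mu(v)$ be the number of isometry classes of manifolds of volume at most $v$ which satisfy the conclusions of Theorem~\ref{thm:main}. There are constants $a,b>0$ such that
\[ v^{av}\leq \mu(v)\leq v^{bv} \]
for all sufficiently large $v$.
\end{theorem}

The same construction strengthens the theorem of Belolipetsky and Lubotzky: any finite group, with any orientation character, is the isometry group of a manifold without hidden symmetries (Proposition~\ref{prop:groups}).

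In Sect.~\ref{sec:main} we deduce Theorem~\ref{thm:main} from a lemma on the existence of suitable pieces, which is proved in Sect.~\ref{sec:blocks}. Theorem~\ref{thm:count} and Proposition~\ref{prop:groups} occupy Sect.~\ref{sec:count}. Sect.~\ref{sec:remarks} treats non-compact manifolds and collects some consequences and questions.

\section{Proof of Theorem 1.1}\label{sec:main}

We regard $\Hyp^n$ as a sheet of the hyperboloid $(x,x)=-1$ in Lorentzian space $\R^{n,1}$, and isometries as linear maps. Fix a totally real number field $k\subset\R$ with $k\neq\Q$. A \emph{$k$-structure} is the $k$-span $V$ of a basis of $\R^{n,1}$, such that $(V,V)\subset k$. It is a quadratic space over $k$. Two quadratic spaces are \emph{similar} if they become isometric after one form is multiplied by an element of $k^\times$.

We use two standard facts. First, if a discrete group has more than two limit points, then the pairs of attracting and repelling fixed points of its loxodromic elements are dense in the set of all pairs of limit points. Second, if $h$ is loxodromic with largest eigenvalue $\lambda$, and with attracting and repelling null vectors $\xi$ and $\eta$, then
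\begin{equation}\label{eq:lox}
h^t u=\lambda^t\,\frac{(u,\eta)}{(\xi,\eta)}\,\xi+O(1)\qquad (t\to+\infty).
\end{equation}

A compact connected hyperbolic $n$-manifold with totally geodesic boundary has the form $H\backslash C$, where $C\subset\Hyp^n$ is a convex set bounded by disjoint hyperplanes, its \emph{walls}. Lemma~\ref{lem:blocks} below provides an integer $d\geq 4$, a compact connected orientable hyperbolic $(n-1)$-manifold $\Sigma$ with an orientation-reversing isometry, and $d+2$ such manifolds
\[ W_i=H_i\backslash C_i,\qquad i\in\{0,1,\dots,d,\ast\}, \]
which are oriented and have the following properties.
\begin{itemize}
\item[(A)] The boundary of $W_i$ consists of $d$ copies of $\Sigma$. Distinct walls of $C_i$ are more than $R$ apart.
\item[(B)] The group $H_i$ preserves a $k$-structure $V_i$, and the $V_i$ are pairwise non-similar.
\item[(C)] Suppose that $g\in\Isom(\Hyp^n)$ preserves $C_i$ and each $H_i$-orbit of walls of $C_i$. Then $g$ preserves orientation, and either $g=1$ or $\dist(x,gx)>R$ for all $x\in\Hyp^n$.
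\end{itemize}
We call the $W_i$ \emph{blocks}.

Let $K_{d+1}$ be the complete graph on $\{0,\dots,d\}$. Take a connected finite covering $X\to K_{d+1}$ and a vertex $x_\ast$ of $X$ above $0$. Give $x_\ast$ the \emph{type} $\ast$, and let the type of every other vertex be its image in $K_{d+1}$. The graph $X$ has no loops or multiple edges, and:
\begin{itemize}
\item[(i)] adjacent vertices have different types;
\item[(ii)] the $d$ neighbours of any vertex have pairwise different types;
\item[(iii)] exactly one vertex has type $\ast$.
\end{itemize}
Place a copy of $W_i$ at each vertex of type $i$, and match its boundary components with the edges at that vertex. For each edge, glue the two corresponding components by an isometry. Since $\Sigma$ has an orientation-reversing isometry, we can make all the orientations agree. The result is a compact oriented hyperbolic manifold $\Gamma\backslash\Hyp^n$.

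The gluing hypersurfaces lift to a locally finite family of disjoint hyperplanes. We call the closures of the complementary regions \emph{chambers}, and the collection of chambers the \emph{tiling}. Each chamber $C$ lies above a vertex of $X$, its \emph{label}, and so has a type $i$. There is an isometry of $\Hyp^n$ which carries $C_i$ to $C$ and conjugates $H_i$ to the stabiliser $\Gamma_C$.

The next lemma says that the tiling depends only on the commensurability class. It is a variant of the arguments in \cite{GPS} and \cite[Lemma~3.5]{GL}, and we include a proof.

\begin{lemma}\label{lem:tiling}
Let $\Gamma$ and $\Gamma'$ be lattices obtained in this way from the same blocks, possibly using different graphs. If $\Gamma\cap\Gamma'$ has finite index in both, then their tilings coincide, together with the types.
\end{lemma}

\begin{proof}
Let $C$ and $C'$ be chambers of the two tilings whose interiors meet. We first show that they have the same type. Put $E=C\cap C'$, $\Gamma''=\Gamma\cap\Gamma'$ and $H=\Gamma_C\cap\Gamma'_{C'}$.

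A compact set $Q$ meets only finitely many chambers of either tiling. The elements $\gamma\in\Gamma''$ with $\gamma Q\cap E\neq\emptyset$ therefore lie in finitely many cosets $H\gamma$. Choosing $Q$ with $\Gamma''Q=\Hyp^n$, we see that $H$ acts cocompactly on $E$. Hence every ideal point of $E$ is a limit point of $H$.

A point of $E$ lies on at most one wall of $C$ and at most one wall of $C'$. As $n\geq 3$, it is an interior point of a geodesic segment in $E$. So in the projective model all extreme points of the compact convex set $\overline E$ are ideal, and $\overline E$ is the convex hull of its ideal points. Since $E$ has non-empty interior, the null vectors representing limit points of $H$ span $\R^{n,1}$. In particular there are more than two limit points.

By \eqref{eq:lox} and the density of fixed point pairs, the real span of $H$ contains the map $u\mapsto(u,\eta)\xi$ for any two limit points $\xi,\eta$. Thus $H$ spans $\End(\R^{n,1})$ over $\R$.

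By (B) the groups $\Gamma_C$ and $\Gamma'_{C'}$ preserve $k$-structures $V$ and $V'$, isometric to the spaces $V_i$ of the respective types. Let $A$ be the $k$-span of $H$. It has dimension at least $(n+1)^2$ over $k$, and lies in both $\End_k(V)$ and $\End_k(V')$. So it equals both. Choose $p\in A$ of rank one, and non-zero vectors $u\in pV$ and $u'\in pV'$. Then $u'=su$ for some $s\in\R^\times$, and
\[ V'=Au'=sAu=sV. \]
The inner product takes values in $k$ on both spaces, so $s^2\in k$ and they are similar. By (B), $C$ and $C'$ have the same type.

If a wall of the second tiling met the interior of $C$, the chambers on its two sides would both have the type of $C$, contrary to (i). Hence $C\subset C'$, and by symmetry $C=C'$.
\end{proof}

Let $\Lambda$ be the group of all isometries of $\Hyp^n$ which permute the chambers and preserve their types. It contains $\Gamma$. Applying Lemma~\ref{lem:tiling} to $\Gamma$ and $g\Gamma g^{-1}$ gives
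\begin{equation}\label{eq:comm}
\Comm(\Gamma)\subset\Lambda .
\end{equation}

We claim that each $g\in\Lambda$ preserves labels. By (iii) it preserves the label of a chamber of type $\ast$. Suppose that it preserves the label $x$ of $C$, and let $C'$ be adjacent to $C$. The labels of $C'$ and $gC'$ are neighbours of $x$ of the same type, so they are equal by (ii). Any two chambers are joined by a chain of adjacent ones, and the claim follows.

As $\Gamma$ is transitive on the chambers with a given label, for every chamber $C$ we have
\begin{equation}\label{eq:product}
\Lambda=\Gamma\,\Lambda_C .
\end{equation}
Two walls of $C$ are in the same $\Gamma_C$-orbit exactly when the chambers beyond them have the same label. Therefore $\Lambda_C$ preserves each of these orbits, and (C) applies to all its elements. By \eqref{eq:product}, $\Lambda$ preserves orientation.

Now let $1\neq g\in\Lambda$ and $x\in\Hyp^n$, and choose a chamber $C$ containing $x$. If $gC=C$, then $\dist(x,gx)>R$ by (C). If $gC\neq C$, then these two chambers have the same type and so are not adjacent. The segment from $x$ to $gx$ then meets two distinct walls of an intermediate chamber, and $\dist(x,gx)>R$ by (A).

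Thus $\Lambda$ is discrete and acts freely. It contains the cocompact lattice $\Gamma$, necessarily with finite index. So $M=\Lambda\backslash\Hyp^n$ is a compact orientable manifold with systole greater than $R$, and by \eqref{eq:comm}
\[ \Lambda\subset\Comm(\Lambda)=\Comm(\Gamma)\subset\Lambda. \]

If a lattice $\Lambda'$ is commensurable with $\Lambda$, then $\Lambda'$ and its normaliser lie in $\Comm(\Lambda')=\Lambda$. Hence $\Lambda'\backslash\Hyp^n$ is an orientable finite cover of $M$, and all its isometries preserve orientation. By Mostow rigidity so do all its homeomorphisms.\hfill\qed

\section{Construction of the blocks}\label{sec:blocks}

Let $\Int$ be the ring of integers of $k$. Throughout this section $\sigma$ runs over the non-identity embeddings $k\to\R$. Recall that only finitely many elements of $\Int$ satisfy given bounds at all the embeddings.

\begin{lemma}\label{lem:blocks}
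For every $n\geq 3$ and $R>0$ there exist $d\geq 4$, a compact connected orientable hyperbolic $(n-1)$-manifold $\Sigma$ with an orientation-reversing isometry, and $d+2$ oriented blocks satisfying \textup{(A)}, \textup{(B)} and \textup{(C)}.
\end{lemma}

\begin{proof}
\emph{The forms.} Put $r=(n+2)(2n+4)$, and fix distinct prime ideals $\p_1,\dots,\p_r$ of $\Int$ not containing $2$. Every residue class modulo a non-zero ideal contains elements with any prescribed signs at the real embeddings. We can therefore choose $c\in\Int$ with $c>0$ and all $c^\sigma<0$, such that
\[ f_0=-cx_0^2+x_1^2+\dots+x_{n-1}^2 \]
is non-degenerate and non-hyperbolic modulo each $\p_i$. (For odd $n$ it suffices that $c\notin\p_i$. For even $n$ we ask that $(-1)^{n/2+1}c$ be a non-square modulo $\p_i$.) Likewise we choose totally positive $a_1,\dots,a_r\in\Int$, with $a_i$ of valuation $1$ at $\p_i$ and of valuation $0$ at the other $\p_j$. Set
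\[ f_i=f_0+a_ix_n^2\qquad(1\leq i\leq r). \]
Each $f_i$ has signature $(n,1)$ and each $f_i^\sigma$ is positive definite. In particular $f_i$ is anisotropic over $k$.

These forms are pairwise non-similar. Over the completion at $\p_i$, with uniformiser $a_i$, any non-degenerate form can be written as $f'\perp a_if''$, where $f'$ and $f''$ are diagonal with unit coefficients. By Springer's theorem \cite[Ch.~VI, \S1]{Lam}, the Witt classes of the reductions of $f'$ and $f''$ are invariants of the form. For $f_i$ both classes are non-zero. For any scalar multiple of $f_j$ with $j\neq i$, one of them is zero.

\smallskip
\emph{The hyperplanes.} For the moment fix $i$, write $f=f_i$ and $a=a_i$, and identify $(\R^{n+1},f)$ with $\R^{n,1}$. The group $\Delta$ of isometries of $\Hyp^n$ with entries in $\Int$ is a cocompact arithmetic lattice. Let $e=(0,\dots,0,1)$. The orbit $\Delta e$ is stable under change of sign, because $\Delta$ contains the reflection in $e^\perp$. For $v\in\Delta e$ put $\Pi(v)=v^\perp\cap\Hyp^n$, and fix a point $o\in\Hyp^n$.

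Choose loxodromic elements $h_0,\dots,h_n\in\Delta$ whose attracting null vectors $\xi_0,\dots,\xi_n$ are linearly independent and whose repelling null vectors are not orthogonal to $e$. Normalise the signs so that $(o,\xi_j)<0$. Then $(\xi_j,\xi_l)<0$ for $j\neq l$. By \eqref{eq:lox}, for large $t$ and suitable signs, the vectors $v_j=\pm h_j^te\in\Delta e$ are linearly independent and satisfy
\begin{equation}\label{eq:config}
(o,v_j)<0,\qquad (v_j,v_l)<-a\cosh R\quad(j\neq l).
\end{equation}
Let $B$ be the matrix with columns $v_0,\dots,v_n$.

For $j\neq l$ the vector $v_j+v_l$ is timelike. So $(x,v_j+v_l)$ has constant sign on $\Hyp^n$, and it is negative at $o$. The closed half-spaces $(x,v_j)\geq 0$ are therefore pairwise disjoint, and none contains $o$. Join $o$ to each $\Pi(v_j)$ by a geodesic segment. This segment meets $\Pi(v_0)\cup\dots\cup\Pi(v_n)$ only at its endpoint. Let $Y$ be the union of these $n+1$ segments.

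\smallskip
\emph{The level.} Consider the sets
\begin{align*}
F&=\{v\in\Delta e:\ \Pi(v)\cap Y\neq\emptyset\},\\
S&=\{t\in\Int:\ |t|\leq a\cosh R,\ \ |t^\sigma|\leq a^\sigma\text{ for all }\sigma\}\cup\{(v_j,v_l):\ 0\leq j,l\leq n\},\\
T&=\{t\in\Int:\ |t|\leq(n+1)\exp R,\ \ |t^\sigma|\leq n+1\text{ for all }\sigma\}.
\end{align*}
The sets $S$ and $T$ are finite. So is $F$: its vectors are bounded because $Y$ is compact, and their conjugates are bounded because $f^\sigma$ is definite. Thus all but finitely many prime ideals $\q$ satisfy
\begin{equation}\label{eq:level}
2\det B\notin\q,\quad\text{and reduction modulo $\q$ is injective on each of $F$, $S$, $T$.}
\end{equation}
We choose one $\q$ which satisfies \eqref{eq:level} for all $r$ forms at once. Let $\Delta(\q)$ be the principal congruence subgroup of $\Delta$, and put $\mathcal V=\Delta(\q)\{v_0,\dots,v_n\}$.

We claim that
\begin{equation}\label{eq:apart}
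|(u,u')|>a\cosh R\qquad\text{for distinct }u,u'\in\mathcal V.
\end{equation}
This is the form of the Margulis--Vinberg argument \cite{MV,BT} that we need. Suppose that $u\in\Delta(\q)v_j$ and $u'\in\Delta(\q)v_l$ have $|(u,u')|\leq a\cosh R$. The Cauchy--Schwarz inequality for $f^\sigma$ shows that $(u,u')\in S$. As $(u,u')\equiv(v_j,v_l)$ modulo $\q$, these two numbers are equal. By \eqref{eq:config} we have $j=l$, so $(u,u')=a$ and $f(u-u')=0$. Since $f$ is anisotropic, $u=u'$.

By \eqref{eq:apart} the hyperplanes $\Pi(u)$, $u\in\mathcal V$, are distinct and more than $R$ apart. In particular, an element of $\Delta(\q)$ which preserves $\Pi(u)$ fixes $u$. Injectivity on $F$ gives $\mathcal V\cap F=\{v_0,\dots,v_n\}$. So $o$ lies on none of these hyperplanes. Let $C$ be the closure of the complementary region containing $o$. Then $C\supset Y$, and every $\Pi(v_j)$ is a wall of $C$, with outward normal $v_j$. Let $H$ be the stabiliser of $C$ in $\Delta(\q)$. It acts cocompactly on $C$, and it preserves the $k$-structure $k^{n+1}$.

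\smallskip
\emph{Property \textup{(C)}.} Let $\mathcal N\subset\pm\mathcal V$ be the set of outward normals $u$ to the walls of $C$, normalised by $f(u)=a$. Suppose that an isometry $g$ preserves $C$ and each $H$-orbit of walls. Then $g$ permutes $\mathcal N$, and $gu\in Hu$ for every $u\in\mathcal N$. In particular $gB$ has entries in $\Int$, and $gB\equiv B$ modulo $\q$. Since $\det B\notin\q$, the matrix $g=(gB)B^{-1}$ has entries in the localisation of $\Int$ at $\q$, and
\begin{equation}\label{eq:cong}
g\equiv 1\pmod\q .
\end{equation}
As $\det g=\pm1$ and $2\notin\q$, we get $\det g=1$. So $g$ preserves orientation.

The $\Int$-span of $\mathcal N$ is a $g$-invariant submodule of $\Int^{n+1}$ of full rank, and hence $\tr g\in\Int$. Each $g^\sigma$ preserves a definite form, so $|(\tr g)^\sigma|\leq n+1$. Suppose now that $\dist(x,gx)\leq R$ for some $x$. Then the eigenvalues of $g$ have modulus at most $\exp R$, so $\tr g\in T$. By \eqref{eq:level} and \eqref{eq:cong} we have $\tr g=n+1$. An isometry of a definite space of dimension $n+1$ with trace $n+1$ is the identity. Therefore $g^\sigma=1$, and $g=1$. This proves (C).

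\smallskip
\emph{The boundary.} Property (C) applies to the elements of $H$, so $W=H\backslash C$ is a compact orientable manifold with totally geodesic boundary. Its boundary components correspond to the $H$-orbits in $\mathcal N$. An element of $\Delta(\q)$ which takes one vector of $\mathcal N$ to another, or to itself, preserves $C$. So these orbits are the non-empty intersections of $\mathcal N$ with the $2n+2$ sets $\pm\Delta(\q)v_j$. The $v_j$ are pairwise incongruent, and thus $W$ has between $n+1$ and $2n+2$ boundary components.

The same observation shows that the stabiliser in $H$ of a wall $\Pi(u)$ is the whole stabiliser of $u$ in $\Delta(\q)$. Since $u\in\Delta e$ and $\Delta(\q)$ is normal in $\Delta$, this group is conjugate to the stabiliser of $e$ in $\Delta(\q)$. The latter is the principal congruence group $\Delta_0(\q)$ of the form $f_0$. Every boundary component is therefore isometric to
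\[ \Sigma=\Delta_0(\q)\backslash\Hyp^{n-1}, \]
which does not depend on $i$. The map $x_1\mapsto-x_1$ normalises $\Delta_0(\q)$ and induces an orientation-reversing isometry of $\Sigma$.

We have built $r=(n+2)(2n+4)$ manifolds, and their numbers of boundary components take at most $n+2$ values. So at least $2n+4$ of them share one value $d$, with $n+1\leq d\leq 2n+2$. Keep $d+2$ of these, orient them, and index them by $0,\dots,d,\ast$.
\end{proof}

\section{Proof of Theorem 1.2}\label{sec:count}

The upper bound is the theorem of \cite{BGLM} quoted in the introduction. For the lower bound, fix the blocks and put $v_{\max}=(d+1)\max_i\Vol(W_i)$.

The group $\pi_1(K_{d+1},0)$ is free of rank $d(d-1)/2\geq 2$, so it has at least $m!$ subgroups of index $m$. Indeed, let one generator act on $\{1,\dots,m\}$ as a fixed $m$-cycle, a second as an arbitrary permutation, and the others trivially. With base point $1$, these pointed transitive actions are pairwise non-isomorphic.

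Each such subgroup determines a pointed covering $(X,x_\ast)$ of degree $m$. Sect.~\ref{sec:main} then produces a manifold $M_X=\Lambda\backslash\Hyp^n$ with
\[ \Vol(M_X)\leq\Vol(\Gamma\backslash\Hyp^n)\leq m\,v_{\max}. \]
The vertices of $X$ are the $\Lambda$-orbits of chambers, and two of them are adjacent exactly when they have adjacent representatives. By Lemma~\ref{lem:tiling}, an isometry $M_X\to M_{X'}$ lifts to an isometry of $\Hyp^n$ which matches the tilings and their types. It therefore induces a type-preserving isomorphism $X\to X'$. This is an isomorphism of pointed coverings, so the two subgroups are equal. We conclude that
\[ \mu(v)\geq\lfloor v/v_{\max}\rfloor!\,, \]
which is at least $v^{av}$ for large $v$ if $a=1/(2v_{\max})$.\hfill\qed

\medskip

Allowing gluings which do not match the orientations, we can also prescribe the symmetries.

\begin{proposition}\label{prop:groups}
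Let $n\geq 3$, let $G$ be a finite group and let $w\colon G\to\{\pm1\}$ be a homomorphism. There is a compact orientable hyperbolic $n$-manifold without hidden symmetries whose full isometry group is $G$, acting freely and with orientation character $w$.
\end{proposition}

\begin{proof}
Take $X$ large enough that there is an epimorphism $\varphi\colon\pi_1(X)\to G$. Assign signs to the edges of $X$ so that their product along any loop is the value of $w\circ\varphi$ on that loop. Glue the blocks so that their orientations agree precisely across the positive edges. In Sect.~\ref{sec:main} the agreement of orientations was used only to show that $\Lambda$ preserves orientation. So we still obtain a torsion-free cocompact lattice $\Lambda=\Comm(\Lambda)$ which preserves labels and satisfies \eqref{eq:product}.

The adjacency graph $\mathcal T$ of the chambers is a tree, since each wall separates $\Hyp^n$. The labels give a $\Lambda$-invariant map $\mathcal T\to X$. Fix a lift of it to the universal cover of $X$. This lift is equivariant under a homomorphism $\pi\colon\Lambda\to\pi_1(X)$. Every edge loop in $X$ lifts to a path in $\mathcal T$ between two chambers with the same label, and so $\pi$ is onto.

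Each chamber inherits an orientation from its block. These orientations are respected by $\Gamma$. By (C) and \eqref{eq:product} they are respected by all of $\Lambda$. They change, relative to a fixed orientation of $\Hyp^n$, exactly across the negative edges. The orientation character of $\Lambda$ is therefore $w\circ\varphi\circ\pi$.

Let $\Lambda_G=\ker(\varphi\circ\pi)$. This group preserves orientation. It is normal in its commensurator $\Lambda$, with quotient $G$, and $\Lambda$ acts freely on $\Hyp^n$. Thus $\Lambda_G\backslash\Hyp^n$ is the required manifold.
\end{proof}

\section{Remarks}\label{sec:remarks}

\subsection{Non-compact manifolds}
For $n\geq 4$, Theorems~\ref{thm:main} and~\ref{thm:count} and Proposition~\ref{prop:groups} also hold for non-compact manifolds of finite volume, if the assertion about the systole is omitted. Take $k=\Q$ and $R=0$, and require in addition that $c\equiv1\pmod 4$. Then $c$ is a sum of three squares, so $f_0$ is isotropic and $\Sigma$ is non-compact. Three points in the proofs change.

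\emph{Disjointness and discreteness.} In \eqref{eq:apart} we may now have $(u,u')=a$ with $u\neq u'$. The two hyperplanes are then asymptotic, but still disjoint. The isometries $g$ considered in (C) satisfy \eqref{eq:cong} and preserve the lattice spanned by $\mathcal N$, so they form a discrete orientation-preserving group. If such a $g$ fixes a point of $\Hyp^n$, then $\tr g\in T$, so $\tr g=n+1$ and $g=1$. Any element of $\Lambda$ which fixes a point, or which is close enough to the identity, preserves a chamber, and in the second case we may prescribe that chamber. Hence $\Lambda$ is discrete and acts freely.

\emph{Completeness.} An end of a block is either a full cusp or a quotient of the part of a horoball between two parallel walls. In the second case a horospherical section has one or two boundary components, and if there are two they have equal volume. Truncate each such end at the level where these components have volume $\delta$, for one small $\delta$. The sections then match under all the gluing isometries. So the glued manifold is a compact manifold with cusps attached, and it is complete.

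\emph{Limit points.} In Lemma~\ref{lem:tiling} we must check that each ideal point $\xi$ of $E$ is a limit point of $H$. If $\xi$ is not a parabolic point of $\Gamma''$, then a ray in $E$ towards $\xi$ returns to $\Gamma''Q$ at arbitrarily late times, for some compact $Q$. The finiteness of the set of cosets $H\gamma$ gives the claim. If $\xi$ is parabolic, a sufficiently deep horosphere at $\xi$ meets only walls through $\xi$, and these form at most two parallel families. Its intersection with $E$ thus contains an affine subspace of dimension $n-3\geq1$. The stabiliser of $\xi$ in $\Gamma''$ acts cocompactly on the horosphere, so by the same coset argument its intersection with $H$ acts cocompactly on this unbounded set. That group is therefore infinite, and $\xi$ is a limit point.

\subsection{Some consequences}
Let $M=\Lambda\backslash\Hyp^n$ be as in Theorem~\ref{thm:main}. By Mostow rigidity, every isomorphism between finite index subgroups of $\Lambda$ is conjugation by an element of $\Lambda$. Every isometry of a finite cover of $M$ is a deck transformation over $M$, so no such cover is a double along a totally geodesic boundary.

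Following \cite{BBKS}, call the fixed point set of a finite subgroup of the commensurator an \emph{fc-subspace}. Our manifolds contain embedded totally geodesic hypersurfaces, but have no proper fc-subspaces.

\subsection{Further questions}
Lemma~\ref{lem:tiling} depends on the use of non-similar forms. We do not know whether the group of $k$-points of a single one of the orthogonal groups of Sect.~\ref{sec:blocks} contains a torsion-free lattice equal to its commensurator. Also, the constants $a$ and $b$ in Theorem~\ref{thm:count} are different, so the theorem does not decide whether almost all commensurability classes, ordered by volume, are chiral.

\end{document}
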